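\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\No}{\mathbf{No}}\newcommand{\Mo}{\mathbf{Mo}}
\newcommand{\On}{\mathbf{On}}\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}\newcommand{\e}{\mathrm{e}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}\newcommand{\fr}{\mathfrak{r}}
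\newcommand{\fs}{\mathfrak{s}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fw}{\mathfrak{w}}\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fS}{\mathfrak{S}}\newcommand{\fW}{\mathfrak{W}}
\newcommand{\eps}{\varepsilon}\newcommand{\ple}{\preccurlyeq}
\newcommand{\pge}{\succcurlyeq}\newcommand{\sq}{\sqsubseteq}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Composition and derivation on the\\ hyperserial field of surreal numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bagayoko and van der Hoeven showed that logarithmic hyperseries can be
evaluated at positive infinite surreal numbers. We extend this evaluation to a
composition law $\No\times\No^{>,\succ}\to\No$ and construct a compatible
derivation on $\No$. These operations satisfy associativity, the chain rule,
monotonicity and Taylor's formula. They make $\No^{>,\succ}$ an ordered group
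and $\No$ a model of the theory of transseries.
\end{abstract}

\section{Introduction}

Conway's field $\No$ of surreal numbers contains the reals and the ordinals
\cite{Con}, and it carries an exponential function \cite{Gon}. On the class
$\PP:=\No^{>,\succ}$ of positive infinite numbers, Bagayoko and van der Hoeven
\cite{BH1} defined hyperlogarithms $L_\gamma$ and hyperexponentials $E_\gamma$
for all ordinals $\gamma$. Their main theorem states that $\No$ is a confluent
hyperserial field with bijective hyperlogarithms. In particular, it provides a
law
\[ \circ:\LL\times\PP\longrightarrow\No, \]
where $\LL$ is the field of logarithmic hyperseries of \cite{DHK}. If we
identify $f\in\LL$ with $f\circ\omega$, then certain numbers become functions
on $\PP$.

Our first aim is to turn \emph{every} number into a function, by replacing
$\LL$ with $\No$ in this law. Our second aim is to differentiate these
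functions and to show that they obey the rules of calculus.

\subsection{Motivation and background}

Van der Hoeven conjectured that surreal numbers can be identified with
hyperseries, that is, with formal growth rates at infinity
\cite{vdH06,ADH18}. A description of numbers as hyperserial expressions in
$\omega$ is given in \cite{BH2}. The remaining part of this program asks for a
derivation and a composition under which numbers behave like germs in a Hardy
field; see the introduction of \cite{Bag24}.

Berarducci and Mantova constructed a derivation on $\No$ \cite{BM18}, with the
same first order theory as the derivation on transseries \cite{ADH19}. They
also defined $f\circ g$ when $f$ is an omega-series, proved that their
derivation is compatible with no composition on $\No$, and asked whether such
a composition exists at all \cite{BM19}. For omega-series, Taylor's formula is
proved in \cite{BagM} and monotonicity in \cite{Man}. Bagayoko constructed both
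operations on the finitely nested hyperseries \cite{Bag22} and studied the
resulting group \cite{Bag25}. The closest result involving infinitely nested
numbers, such as
\[ \sqrt\omega+\e^{\sqrt{\log\omega}+\e^{\sqrt{\log\log\omega}+\cdots}}, \]
is \cite[Theorem~2]{Bag24}. It defines $f\circ g$ when $f$ only involves
strengths below some $\lambda$ and all $L_\gamma g$ with $\gamma<\lambda$ are
monomials. To our knowledge, neither a composition on all of $\No$ nor a
derivation on $\No$ compatible with the $L_\gamma$ has been constructed before.

\subsection{General overview and summary of the results}

Section~\ref{s:basic} contains reminders. In Section~\ref{s:nested} we build
$\No$ from $\LL$ by adjoining hyperexponentials and infinitely nested
expansions, which we call chains. The shape of these expansions comes from
\cite{BH2}, the use of simplicity to control them from \cite{BM18,BH2}, and the
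idea of such a filtration from \cite{Bag24}. We prove what we need directly,
for the reason given in Remark~\ref{r:sym}.

Many chains share the same expansion. In Section~\ref{s:labels} we tell them
apart by labels, which composition will preserve. This follows the use of
nested indices in \cite{BH2,Bag24}. However, periodic expansions such as
$E_\alpha(\omega-1/E_\alpha(\omega-1/\cdots))$ need a different labelling,
because composition can send chains with a common expansion to chains with
different expansions.

Section~\ref{s:comp} constructs the composition. Summability is deduced from a
bound on supports in the spirit of the near-supports of \cite{Bag22}. The image
of a chain is singled out by a summability condition that is stable under
composition, and this yields associativity. Section~\ref{s:der} obtains the
derivation from composition with $\omega+\ft$ for very small $\ft$.
Section~\ref{s:calc} proves the rules of calculus. Writing
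$a^\dagger:=\partial a/a$, our main result is as follows.

\begin{theorem}\label{t:main}
There are a law $\circ:\No\times\PP\to\No$ extending that of \cite{BH1} and a
derivation $\partial$ on $\No$ extending that of $\LL$, such that the following
hold for all $f\in\No$ and $g,h\in\PP$.
\begin{enumerate}
\item[(a)] The map $f\mapsto f\circ g$ is a strongly linear automorphism of the
ordered field $\No$. It commutes with $\exp$ and with all $L_\gamma$ and
$E_\gamma$.
\item[(b)] We have $(f\circ g)\circ h=f\circ(g\circ h)$ and $f\circ\omega=f$,
and $(\PP,\circ)$ is a group with identity $\omega$.
\item[(c)] The derivation is strongly linear with kernel $\R$. We have
$\partial g>0$ and $\partial(f\circ g)=((\partial f)\circ g)\,\partial g$.
\item[(d)] If $g<h$, then $f\circ h-f\circ g$ has the sign of $\partial f$.
\item[(e)] If $\delta\prec g$ and $(\fm^\dagger\circ g)\delta\prec1$ for all
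$\fm\in\supp f$, then
\[ f\circ(g+\delta)=\sum_{n\ge0}\frac{(\partial^nf)\circ g}{n!}\,\delta^n. \]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:more}
The derivation $\partial$ is surjective, and $(\No,\partial)$ is elementarily
equivalent to the ordered differential field of logarithmic-exponential
transseries. For each $g>\omega$, there is a $V\in\PP$ with $V\circ g=V+1$. So
the ordered group $\PP$ has exactly three conjugacy classes.
\end{theorem}

The construction of $\circ$ depends on a choice of labels, and we do not claim
that $\circ$ is unique. The derivation does not depend on this choice
(Proposition~\ref{p:der}).

\section{Basic notions}\label{s:basic}

\subsection{Series and simplicity}

We work in NBG set theory with global choice. We view $\No$ as the field
$\R[[\Mo]]$ of well-based series with set-sized supports. We write $\fd(a)$ for
the dominant monomial of $a\ne0$, we use $\prec,\ple,\asymp,\sim$ as usual, and
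we set $y^+:=\max(y,1/y)$ for $y>0$. The monomials are the exponentials of the
\emph{purely infinite} numbers, those with support $\succ1$.

A class of monomials is \emph{well-based} if it contains no strictly increasing
sequence. A family is \emph{summable} if the union of its supports is
well-based and each monomial occurs in finitely many members. A linear map is
\emph{strongly linear} if it preserves summable families and their sums. We use
Neumann's lemmas freely. In particular, a well-based class of monomials $\ple1$
generates a well-based monoid, and a summable family stays summable when its
members are multiplied by numbers supported in one well-based set.

We need the following facts about the simplicity relation $\sq$; see
\cite{Gon}.
\begin{description}
\item[S1] A non-empty convex class has an element that is $\sq$ all its
members. Each truncation of $x$ is $\sq x$, and $\fd(x)\sq x$ if $x>0$.
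\item[S2] If $x\sq y$ and $x,y\prec\supp\varphi$, then
$\varphi\pm x\sq\varphi\pm y$.
\item[S3] Inversion preserves $\sq$ on $\Mo$. For monomials $\fc\succ1$ we have
$\exp\fd(\log\fc)\sq\fc$. If $\fc\sq\fc'$ are infinite monomials with
$\log\fc,\log\fc'\prec\supp\psi$, then
$\e^\psi\fc^{\pm1}\sq\e^\psi(\fc')^{\pm1}$.
\item[S4] If $\log\fc$ is an infinite monomial, then
$\log\fc=\{\R,r\log\fc'\mid r\log\fc'',\fc^r\}$. Here $r$ ranges over $\R^>$,
and $\fc'<\fc<\fc''$ range over certain infinite monomials that are strictly
simpler than $\fc$.
\end{description}
Fact S2 follows from the recursive formula for sums, since by S1 no
$\varphi'\sqsubset\varphi$ satisfies $\varphi-\varphi'\prec\supp\varphi$. For
S3 and S4, recall that Conway's map $x\mapsto\omega^x$ is an isomorphism
$(\No,+,<,\sq)\to(\Mo,\cdot,\prec,\sq)$. Both facts then follow from Gonshor's
formula $\log\omega^{\sum r_i\omega^{b_i}}=\sum r_i\omega^{h(b_i)}$, where $h$
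is the increasing function $h(b)=\{0,h(b_L)\mid h(b_R),\omega^b/n\}$
\cite[Chapter~10]{Gon}.

\subsection{The hyperserial structure}

A \emph{strength} is an ordinal $\omega^\mu$. It is a \emph{limit strength} if
$\mu$ is a non-zero limit ordinal. The letters $\alpha,\lambda$ denote
strengths.

The monomials of $\LL$ are the set-sized products
$\prod\ell_\gamma^{r_\gamma}$, and the subfield $\LL_{<\alpha}$ only uses
indices $\gamma<\alpha$. We have
$\ell_\gamma'=\prod_{\rho<\gamma}\ell_\rho^{-1}$ and
$\ell_{\alpha\omega}\circ\ell_\alpha=\ell_{\alpha\omega}-1$. Moreover
$\ell_\rho\circ\ell_\gamma=\ell_{\gamma+\rho}$ if $\gamma\in\alpha\On$ and
$\rho<\alpha\omega$. For $\gamma<\alpha$, there is a series
$\ell_\alpha^{\uparrow\gamma}$ with
$\ell_\alpha^{\uparrow\gamma}\circ\ell_\gamma=\ell_\alpha$, and its derivative
lies in $\LL_{<\alpha}$. We use the following results from
\cite[Theorem~1.1 and Sections~4--6]{BH1}, which build on \cite{BHK}.
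\begin{description}
\item[H1] For $a\in\PP$, the map $f\mapsto f\circ a$ is a strongly linear
ordered field embedding $\LL\to\No$, with $(f\circ g)\circ a=f\circ(g\circ a)$.
We have $f\circ(a+\delta)=\sum(f^{(n)}\circ a)\delta^n/n!$ for $\delta\prec a$.
Each $L_\gamma:a\mapsto\ell_\gamma\circ a$ is an increasing bijection of $\PP$,
with inverse $E_\gamma$, and $L_1=\log$.
\item[H2] Let $\Mo_\alpha:=\{a\in\PP:L_\gamma a\in\Mo\text{ for all
}\gamma<\alpha\}$. The classes
$\E_\alpha[a]:=\{b\in\PP:L_\gamma b\asymp L_\gamma a\text{ for some
}\gamma<\alpha\}$ form a convex partition of $\PP$. The simplest element
$\fd_\alpha(a)$ of $\E_\alpha[a]$ is its only element in $\Mo_\alpha$. We have
$\fd_\alpha(a)=\omega$ for large $\alpha$.
\item[H3] Let $\fo_1(a):=\{\delta:\delta\ple1\}$ and, for $\alpha>1$, let
$\fo_\alpha(a)$ be the class of all $\delta$ with $\delta\prec1/L_\gamma a$ for
some $\gamma<\alpha$. Then $b\in\E_\alpha[a]$ if and only if
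$L_\alpha b-L_\alpha a\in\fo_\alpha(a)$. The number
$u_\alpha(a):=L_\alpha\fd_\alpha(a)$ is obtained from $L_\alpha a$ by deleting
the terms in $\fo_\alpha(a)$.
\item[H4] For $\alpha>1$ and $\fa\in\Mo_\alpha$, we have
\[ L_\alpha\fa=\Bigl\{\R,\ L_\alpha\fa'+\frac1{L_\gamma\fa'}\Bigm|
L_\alpha\fa''-\frac1{L_\gamma\fa},\ L_\gamma\fa\Bigr\}, \]
where $\gamma<\alpha$, and where $\fa'<\fa<\fa''$ range over the elements of
$\Mo_\alpha$ that are strictly simpler than $\fa$.
\end{description}
If $\alpha>1$, then H1 gives $L_\gamma a-L_\gamma\fd_\alpha(a)\prec1$ for all
large $\gamma<\alpha$. We write $\equiv$ for congruence modulo $\Z$.

\begin{lemma}\label{l:u}
Let $\alpha>1$. We have $u_\alpha(L_\gamma a)\equiv u_\alpha(a)$ for
$\gamma<\alpha$, with equality if $\alpha$ is a limit strength. If
$\fc\in\Mo_\lambda$, $\beta<\lambda$ and $\alpha\le\lambda$, then
$u_\alpha(L_\beta\fc)\equiv L_{\beta+\alpha}\fc$. If moreover $\alpha<\lambda$,
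then $L_{\beta+\alpha}\fc\in\Mo_{\alpha\omega}$.
\end{lemma}

\begin{proof}
For the first claim we may assume that $\gamma$ is a strength, so that
$L_{\gamma\omega}L_\gamma a=L_{\gamma\omega}a-1$. If $\gamma\omega<\alpha$,
then $L_\gamma a\in\E_\alpha[a]$. If $\gamma\omega=\alpha$, then we apply H3.
For the rest, write $\beta=\beta'+\beta''$ with $\beta'\in\alpha\On$ and
$\beta''<\alpha$. Then $L_\beta=L_{\beta''}L_{\beta'}$, and
$L_\rho L_{\beta'}=L_{\beta'+\rho}$ for $\rho<\alpha\omega$.
\end{proof}

For a limit strength $\alpha$ and $x>0$, it follows that
\begin{equation}\label{e:lim}
x<\E_\alpha[b]\iff x<L_\gamma b\text{ for all }\gamma<\alpha\iff
1/x\notin\fo_\alpha(b).
\end{equation}

\begin{lemma}\label{l:T}
Let $\fb\in\Mo_\alpha$, $\gamma<\alpha$ and
$\Lambda_\rho:=\prod_{\rho<\sigma<\alpha}L_\sigma\fb$. For $c\in\PP$, put
$\eta:=L_{\gamma+1}c-L_{\gamma+1}\fb$ and
$X:=\Lambda_\gamma(L_\alpha c-L_\alpha\fb)$. Then $\eta\prec1$ if and only if
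$X\prec1$, in which case
\[ X=\eta+\sum_{n\ge2}h_n\eta^n,\qquad \eta=X+\sum_{n\ge2}\tilde h_nX^n. \]
Here $h_n,\tilde h_n$ do not depend on $c$, and each of their monomials is a
product of $n-1$ factors $\Lambda_\rho/\Lambda_\gamma$ with
$\gamma<\rho<\alpha$.
\end{lemma}

\begin{proof}
If $\alpha=1$, then $X=\eta$. Otherwise, expand
$\ell_\alpha^{\uparrow(\gamma+1)}$ at $L_{\gamma+1}\fb$ by H1. The first
derivative is $1/\Lambda_\gamma$, and each further derivation multiplies
monomials by factors $\Lambda_\rho/\Lambda_\gamma$. Formal reversion preserves
this shape. The reverted series converges for all $X\prec1$, which gives the
equivalence since $L_\alpha$ is injective.
\end{proof}

\subsection{Closed subfields}

A subfield $K=\R[[\mathfrak M]]$ of $\No$ is \emph{closed} if $\omega\in K$ and
$\LL\circ(K\cap\PP)\subseteq K$. It is then stable under each $u_\alpha$. A
\emph{morphism} $\Phi:K\to\No$ is a strongly linear ordered field embedding
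such that $\Phi(f\circ a)=f\circ\Phi a$ for all $f\in\LL$ and $a\in K\cap\PP$.
For a class $S$ of infinite monomials, we put $K(S):=\R[[\exp\R[[S]]]]$.

\begin{lemma}\label{l:crit}
Let $K\ni\omega$ be either $K(S)$ with $S\subseteq K(S)$, or $\R[[\fS]]$ for a
convex subgroup $\fS$ of $\Mo$. Let $\Phi:K\to\No$ be a strongly linear ordered
field embedding that commutes with $\log$. Call $f\in\LL$ \emph{good at} $a$ if
$f\circ a\in K$ and $\Phi(f\circ a)=f\circ\Phi a$. Assume that whenever
$\alpha>1$, $\fa\in\Mo_\alpha$ and $L_\gamma\fa\in K$ for all large
$\gamma<\alpha$, the series $\ell_\alpha^{\uparrow\gamma}$ is good at
$L_\gamma\fa$ for arbitrarily large $\gamma<\alpha$. Then $K$ is closed and
$\Phi$ is a morphism.
\end{lemma}

\begin{proof}
In both cases $K$ is stable under $\log$. If all $\ell_\gamma$ with
$\gamma<\alpha$ are good everywhere, then so is all of $\LL_{<\alpha}$, by
strong linearity and the identity
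$(\prod\ell_\gamma^{r_\gamma})\circ a=\exp\sum r_\gamma\log L_\gamma a$. So it
suffices to show by induction on $\alpha>1$ that $\ell_\alpha$ is good at each
$a\in K\cap\PP$. Let $\fa:=\fd_\alpha(a)$. For large $\gamma<\alpha$ we have
$L_\gamma a=L_\gamma\fa+\delta$ with $\delta\prec1$, so both summands lie in
$K$. Now expand $\ell_\alpha^{\uparrow\gamma}\circ(L_\gamma\fa+\delta)$ by H1.
\end{proof}

In particular, $\R[[\fS]]$ is closed for each convex subgroup $\fS\ni\omega$,
because $\supp L_\alpha\fa$ lies between $1/L_\gamma\fa$ and $L_\gamma\fa$.

\section{Nested numbers}\label{s:nested}

\subsection{Chains}

\begin{definition}
A \emph{chain} is a sequence $\fc=(\fc_k)_{k\ge0}$ such that, for each $k$, we
have $\fc_k\in\Mo_{\alpha_k}\setminus\Mo_{\alpha_k\omega}$, $\log\fc_k\in\Mo$
and
\[ L_{\alpha_k}\fc_k=\varphi_k+\eps_k\fm_k,\qquad
\fm_k=\e^{\psi_k}\fc_{k+1}^{\iota_k}, \]
where $\eps_k,\iota_k\in\{\pm1\}$, $\log\fc_{k+1}\prec\supp\psi_k$ and
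$\fm_k\prec\supp\varphi_k$. Its \emph{code} is the sequence
$\Sigma=(\alpha_k,\varphi_k,\eps_k,\psi_k,\iota_k)_k$.
\end{definition}

The term $\fc_k$ determines the $k$-th entry of the code and all later terms.
Since $\fc_k\notin\Mo_{\alpha_k\omega}$ and $\log\fc_k\in\Mo$, the code has the
following properties.
\begin{description}
\item[C1] If $\alpha_k=1$, then $\varphi_k=0$.
\item[C2] If $\varphi_k=\psi_k=0$, then $\alpha_{k+1}\le\alpha_k$.
\item[C3] We have $(\varphi_k,\psi_k)\ne(0,0)$ for infinitely many $k$.
\end{description}
We call any sequence $\Sigma$ with purely infinite $\psi_k$ and with these
properties a \emph{code}.

The \emph{cut} of $x$ over a field $K\not\ni x$ is the class of numbers that
compare with each element of $K$ as $x$ does. If $K\supseteq\R$ is stable under
$L_\gamma$ and $E_\gamma$, then $L_\gamma$ permutes the cuts contained in $\PP$.

\begin{proposition}\label{p:exist}
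Let $K\ne\No$ be closed and stable under $\exp$ and all $E_\gamma$. Then there
is a chain with no term in $K$, such that all $\varphi_k,\psi_k$ lie in $K$.
\end{proposition}

\begin{proof}
Call a cut over $K$ \emph{monomial} if it contains a monomial. No element of
such a cut is $\asymp$ to an element of $K$, and its simplest element is a
monomial. Since $K\ne\No$, monomial cuts exist.

\emph{Step 1.} Let $\fm$ be the simplest element of a monomial cut. Write
$\log\fm=\psi+\iota\theta$, where $\psi$ is the longest truncation in $K$,
$\iota=\pm1$ and $\theta>0$. The cut of $\theta$ is monomial. Let $\fc$ be
simplest in the cut $C$ of $\e^\theta$. The number $\exp\fd(\log\fc)\sq\fc$
lies in $C$, so $\log\fc$ is a monomial. We have $\log\fc\prec\supp\psi$. By
S3, the number $\e^\psi\fc^\iota$ is $\sq\fm$. It lies in the cut of $\fm$, so
it equals $\fm$.

\emph{Step 2.} There is a largest $\alpha$ with
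$\E_\alpha[\fc]\cap K=\varnothing$, since this condition holds for $\alpha=1$,
passes to limits, and eventually fails by H2. If $x\in C$ and
$a\in K\cap\E_\alpha[x]$, then $x$, and hence $\fc$, lies between two numbers
$E_\gamma(r^{\pm1}L_\gamma a)\in K$ with $\gamma<\alpha$ and $r\in\R^>$. This
is impossible. So $C$ is a union of classes $\E_\alpha[x]$, and
$\fc\in\Mo_\alpha$. By maximality, some $L_{\alpha n}\fc$ is $\asymp$ to an
element of $K$. Hence $\fc\notin\Mo_{\alpha\omega}$, and the cut $D:=L_\alpha C$
differs from $C$.

Observe that a cut containing $L_\gamma\fc$ for all large $\gamma<\alpha$ must
be $C$. Indeed, if $\alpha>1$, it contains $L_\gamma\fc$ and
$L_\gamma L_\gamma\fc$ for some $\gamma=\omega^\mu n$, and we apply $E_\gamma$.
It follows that $D<L_\gamma\fc$ for all $\gamma<\alpha$.

If $\alpha=1$, then all of $D$ lies between the options in S4. So $\log\fc$ is
the simplest element of the monomial cut $D$, and we return to Step~1 with this
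element.

Let $\alpha>1$. Write $L_\alpha\fc=\varphi+\eps t$, where $\varphi$ is the
longest truncation in $K$, $\eps=\pm1$ and $t>0$. The cut $C'$ of $t$ is
monomial, $D=\varphi+\eps C'$, and $t\notin\fo_\alpha(\fc)$ by H3. Let $\fn$ be
the simplest element of $C'\setminus\fo_\alpha(\fc)$. It is a monomial, and
$v:=\varphi+\eps\fn\sq L_\alpha\fc$ by S2. Conversely, $v$ lies between the
options in H4. Indeed $\E_\alpha[\fa']<C<\fa''$, so the left options lie below
$D$, while $v+1/L_\gamma\fc\in D<L_\alpha\fa''$. Hence $L_\alpha\fc=v$.

If $C'$ does not meet $\fo_\alpha(\fc)$, then we return to Step~1 with $\fn$.
If we can always return to Step~1, then we obtain the required chain.

\emph{Step 3.} Suppose that $C'$ meets $\fo_\alpha(\fc)$. Then $1/C'$ contains
$L_\gamma\fc$ for all large $\gamma<\alpha$, so $1/C'=C$ and
$L_\alpha C=\varphi+\eps/C$. Thus $L_\alpha L_\gamma\fc-L_\alpha\fc\prec1$ for
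all $\gamma<\alpha$, so $\alpha$ is a limit strength.

Put $\fc_0:=\fc$. Given $\fc_k\in C\cap\Mo_\alpha$, write
$L_\alpha\fc_k=\varphi+\eps t_k$. The class
$\{x\in C:x<\E_\alpha[\fc_k]\}$ contains $1/t_k$, by H3 and \eqref{e:lim}. Let
$\fc_{k+1}\in\Mo_\alpha$ be its simplest element. Step~2 gives $t_0=1/\fc_1$.
Since $\fc_1<\fc_0$ and $t_1\succ1/\fc_1$, we have $\eps=-1$.

We get $t_k=1/\fc_{k+1}$ by induction on $k$, using the argument of Step~2. The
only new options come from numbers $\fa\in C\cap\Mo_\alpha$ with
$\fa\sqsubset\fc_k$. These satisfy $\fa\ge\fc_{k-1}$, whence
\[ L_\alpha\fa-1/L_\gamma\fc_k\ \ge\ \varphi-1/\fc_k-1/L_\gamma\fc_k\ >\
\varphi-1/\fc_{k+1}. \]
So $(\fc_k)$ is the required chain.
\end{proof}

\subsection{A filtration of $\No$}

A \emph{hull} of a code is a set-sized field $H\supseteq\R$ that contains the
$\varphi_k,\psi_k$ and their monomials, and that is stable under $\exp$,
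$\log$, and all $L_\gamma,E_\gamma$ with $\gamma\le\sup_k\alpha_k$.

We define increasing classes $S_\xi$ for $\xi\in\On$, and put
$K_\xi:=K(S_\xi)$. Let $S_0:=\{L_{\gamma+1}\omega:\gamma\in\On\}$, so that
$K_0=\LL\circ\omega$. At limits we take unions. To \emph{adjoin $\fc$ with
strength $\lambda$} means to add all $L_{\gamma+1}\fc$ with $\gamma<\lambda$ to
$S_\xi$. We allow two kinds of steps.
\begin{description}
\item[E] Adjoin, with strength $\lambda$, some $\fc\in\Mo_\lambda$ with
$\log\fc\in\Mo$ and $L_\lambda\fc\in K_\xi$.
\item[N] Adjoin, with strengths $\alpha_k$, all terms of a chain that has no
term in $K_\xi$ and whose code has a hull in $K_\xi$.
\end{description}
Order all possible steps in type $\On$. We obtain $S_{\xi+1}$ by the first step
that is allowed and enlarges $S_\xi$, if there is one. We have
$S_\xi\subseteq K_\xi$. If $\fc$ is adjoined with strength $\lambda$ at step
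$\xi$, then $L_\gamma\fc\in K_{\xi+1}$ for all $\gamma\le\lambda$.

\begin{lemma}\label{l:closed}
Each $K_\xi$ is closed. Let $\xi>0$ and let $\Phi:K_\xi\to\No$ be a strongly
linear ordered field embedding that commutes with $\log$ and is a morphism on
each earlier $K_\zeta$. If $\xi$ is a successor, assume that
$\Phi L_\gamma\fc=L_\gamma\Phi\fc$ whenever $\fc$ was adjoined with strength
$\lambda\ge\gamma$ in the last step. Then $\Phi$ is a morphism.
\end{lemma}

\begin{proof}
We use induction on $\xi$ and Lemma~\ref{l:crit}, with $\Phi=\mathrm{id}$ for
the first claim. Let $\fa\in\Mo_\alpha$ be as in that lemma. For a large
successor $\gamma<\alpha$ we have $L_\gamma\fa\in S_\xi$. We are done if some
$L_\rho\fa$ with $\gamma\le\rho<\alpha$ lies in an earlier $K_\zeta$. Assume
not. Then $L_\gamma\fa=L_{\beta+1}\fc$, where $\fc$ was adjoined in the last
step with strength $\lambda>\beta$.

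Suppose that $\lambda<\alpha$. Then
$L_\lambda\fc\equiv L_\rho\fa\in\Mo_{\lambda\omega}$ for some
$\rho\in[\gamma,\alpha)$, trivially if $\lambda=1$ and by Lemma~\ref{l:u}
otherwise. In a step E this puts $L_\rho\fa$ in $K_{\xi-1}$. In a step N the
least monomial of $L_\lambda\fc$ is not $1$, so $L_\lambda\fc=L_\rho\fa$ and
$\fc\in\Mo_{\lambda\omega}$. Both are impossible.

So $\lambda\ge\alpha$, and $L_\alpha\fa\equiv L_{\beta+\alpha}\fc$ by
Lemma~\ref{l:u}. As $f\mapsto f\circ\fc$ is injective, we get
$\ell_\alpha^{\uparrow\gamma}\circ\ell_{\beta+1}\equiv\ell_{\beta+\alpha}$ in
$\LL$. Since $\beta+\alpha\le\lambda$, the series
$\ell_\alpha^{\uparrow\gamma}$ is good at $L_\gamma\fa$.
\end{proof}

\begin{proposition}
We have $\No=\bigcup_\xi K_\xi$.
\end{proposition}

\begin{proof}
Since supports are sets, the union $K$ equals $K(\bigcup S_\xi)$ and is closed.
A step has only a set of predecessors, so it cannot stay allowed and enlarging
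forever. By the steps E of strength $1$, the field $K$ is stable under $\exp$.
It is stable under $E_\alpha$, by induction on $\alpha>1$. Indeed, if
$L_\alpha c\in K$, then $u_\alpha(c)\in K$, so $\fd_\alpha(c)\in K$ by a
step~E. Lemma~\ref{l:T} then gives $L_{\gamma+1}c\in K$ for some
$\gamma<\alpha$, whence $c\in K$. If $K\ne\No$, then
Proposition~\ref{p:exist} yields a step N that stays allowed and enlarging
forever.
\end{proof}

\begin{lemma}\label{l:ind}
Let $\fS\ni\omega$ be a convex subgroup of $\Mo$. Let $Y\subseteq\fS$ contain
all $L_\gamma\omega$ and satisfy the following conditions.
\begin{enumerate}
\item[(i)] If $\fm\in\fS$ and $\supp\log\fm\subseteq Y$, then $\fm\in Y$.
\item[(ii)] If $\alpha>1$, $\fc\in\Mo_\alpha$, $\gamma<\alpha$,
$L_\gamma\fc\in\fS$ and $\supp L_\alpha\fc\subseteq Y$, then
$L_\gamma\fc\in Y$.
\item[(iii)] If the chain adjoined at step $\xi$ has almost all its terms in
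$\fS$, and if $\fS\cap K_\xi\subseteq Y$, then $\fm_k\in Y$ for all large $k$.
\end{enumerate}
Then $Y=\fS$.
\end{lemma}

\begin{proof}
By (i), it suffices to prove $\fS\cap S_\xi\subseteq Y$ by induction on $\xi$.
Steps E follow from (ii), because $\R[[\fS]]$ is closed. For a step N, start
from (iii). Then use (ii) and (i) alternately to decrease $k$, for as long as
the monomials concerned lie in $\fS$.
\end{proof}

\subsection{Recognizing chains}

A sequence $(c_k)$ in $\PP$ \emph{follows} a code if, for all large $k$, the
number $y_k:=\e^{\psi_k}c_{k+1}^{\iota_k}$ satisfies
\[ \log c_{k+1}\prec\supp\psi_k,\quad y_k\prec\supp\varphi_k,\quad
y_k\notin\fo_{\alpha_k}(c_k),\quad L_{\alpha_k}c_k-\varphi_k\sim\eps_ky_k. \]
In that case we have
\begin{equation}\label{e:scale}
c_{k+1}\ple y_k^+\ple L_{\gamma+1}c_k\qquad(\gamma<\alpha_k).
\end{equation}
A chain follows its own code, by H3.

\begin{proposition}\label{p:key}
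If $(c_k)$ follows $\Sigma$, then from some index on, the $\fd(c_k)$ form a
chain with code $\Sigma$, and $c_k\sim\fd(c_k)$. Up to a shift of indices, this
is a tail of a chain adjoined in a step N.
\end{proposition}

\begin{proof}
We may assume that the conditions hold for all $k$. Put $\fn_k:=\fd(y_k)$,
$\fp_k:=\fd(\log c_k)$ and $v_k:=u_{\alpha_k}(c_k)$. By H3 we have
$v_k-\varphi_k\sim\eps_ky_k$. So $\fn_k\ne1$ lies in $\supp v_k$, and
$\varphi_k$ is the part of $v_k$ above $\fn_k$. Likewise,
$\fp_{k+1}\in\supp\log\fn_k$, and $\psi_k$ is the part of $\log\fn_k$ above
$\fp_{k+1}$.

We first claim that we never have both $\varphi_k=0$ and
$\fn_k\in\Mo_{\alpha_k\omega}$. Otherwise $\log\fn_k$ is a monomial, so
$\psi_k=0$ and $\fd(c_{k+1})=\fn_k$. By C2 we get
$v_{k+1}=L_{\alpha_{k+1}}\fn_k\in\Mo_{\alpha_{k+1}\omega}$. So the same
situation occurs at $k+1$, and so on, contrary to C3.

If $\alpha_k=1$, then $\fn_k=\fp_k$. Otherwise
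$v_k\equiv u_{\alpha_k}(\fp_k)$. Hence $\fp_k\in K_\xi$ implies
$\fn_k\in K_\xi$, which implies $\fp_{k+1}\in S_\xi$. Let $\xi$ be least such
that $S_\xi$ contains some $\fp_k$, and hence all later ones. No $\fn_k$ lies
in an earlier $K_\zeta$. For large $k$, we have $\fp_k=L_{\beta+1}\fa$ with
$\beta<\lambda$, where $\fa$ was adjoined with strength $\lambda$ at step
$\xi-1$, or else $\xi=0$, $\fa=\omega$ and $\lambda$ is arbitrarily large. The
claim and Lemma~\ref{l:u} exclude $\lambda>\alpha_k$. So $\xi>0$,
$\lambda\le\alpha_k$ and $\fn_k\in\supp u_{\alpha_k}(\fa)$. In particular,
$u_{\alpha_k}(\fa)\notin K:=K_{\xi-1}$.

In a step E we would have $u_\alpha(\fa)\in K$ for all $\alpha\ge\lambda$. So
the step adjoins a chain $\fc'$, whose data we mark with primes, and
$\fa=\fc'_j$ for some $j$. We have $u_\alpha(\fc'_j)\in K$ for all
$\alpha>\alpha'_j$. To see this, let $i\ge j$ be least with
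$(\varphi'_i,\psi'_i)\ne(0,0)$. By C2 and Lemma~\ref{l:u}, the number
$u_\alpha(\fc'_j)$ is congruent to $u_\alpha(\varphi'_i)$ if $\varphi_i'\ne0$,
and to $u_\alpha(\psi'_i)$ otherwise.

Hence $\alpha_k=\alpha'_j$, and $\fn_k$ is the only monomial $\fm'_j$ of
$L_{\alpha'_j}\fc'_j$ outside $K$. Similarly $\fp_{k+1}=\log\fc'_{j+1}$. It
follows that $\psi_k=\psi'_j$, $\iota_k=\iota'_j$ and
$\fd(c_{k+1})=\fc'_{j+1}$. We repeat the argument at $k+1$ with
$\fa=\fc'_{j+1}$. From then on $v_{k+1}=L_{\alpha'_{j+1}}\fc'_{j+1}$, so the
entries $\varphi$ and $\eps$ agree too. We also get $y_{k+1}\sim\fm'_{j+1}$,
whence $c_{k+2}\sim\fc'_{j+2}$.
\end{proof}

We call $(\fd(c_k))$ \emph{the chain of} $(c_k)$. From now on we identify two
chains, codes or sequences when they agree for all large $k$, and a hull of a
tail of a code counts as a hull. We do not identify a sequence with its shifts.

\section{Labelling the chains}\label{s:labels}

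\subsection{Realizations}

For arbitrary numbers $\varphi_k,\psi_k$, a \emph{solution} of
$(\alpha_k,\varphi_k,\eps_k,\psi_k,\iota_k)_k$ is a sequence $(c_k)$ in $\PP$
such that, for large $k$,
\[ L_{\alpha_k}c_k=\varphi_k+\eps_ky_k,\qquad
y_k:=\e^{\psi_k}c_{k+1}^{\iota_k}. \]
Here $c_{k+1}\mapsto c_k$ is a monotone bijection between convex classes, with
direction $\eps_k\iota_k$. We write $l_k:=\log c_k$. We put $\mu_k:=L_2c_k$ if
$\alpha_k>1$, and $\mu_k:=l_{k+1}$ if $\alpha_k=1$.

A \emph{perturbation} of the code of a chain $\fb$ is obtained by adding
numbers $\delta_k\prec\fm_k$ to the $\varphi_k$ and numbers $\theta_k\prec1$ to
the $\psi_k$.

\begin{lemma}\label{l:pert}
Given such a perturbation and a large $k$, each positive $c_k\asymp\fb_k$
starts a solution with $c_j\sim\fb_j$ for all $j>k$.
\end{lemma}

\begin{proof}
By H3 we have $L_{\alpha_k}c_k-L_{\alpha_k}\fb_k\prec\fm_k$. So $y_k\sim\fm_k$
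and $c_{k+1}\sim\fb_{k+1}$.
\end{proof}

Let $\fc$ be a chain with code $\Sigma$. Let $K=K_\xi$ contain a hull $H$ but
no term of $\fc$, and let $\Phi$ be a morphism on $K$. We obtain $\Sigma^\Phi$
by applying $\Phi$ to all $\varphi_k,\psi_k$. We say that $x'$ \emph{matches
$x$ over $H$} if $x'-\Phi a$ has the sign of $x-a$ for all $a\in H$. A
\emph{$\Phi$-realization} is a solution $c$ of $\Sigma^\Phi$ such that $c_k$
matches $\fc_k$ over $H$ for large $k$.

The monotone maps that relate $c_k$, $L_\gamma c_k$, $y_k$ and $c_{k+1}$
correspond under $\Phi$ to maps that preserve $H$ in both directions. So
matching passes from each of these numbers to the others. Since $H$ is a set,
realizations exist.

\begin{lemma}\label{l:margin}
At each index where $c_k$ matches $\fc_k$, a $\Phi$-realization satisfies
\begin{equation}\label{e:adm}
l_{k+1}\prec\Phi(\supp\psi_k),\qquad y_k\prec\Phi(\supp\varphi_k),\qquad
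y_k\notin\fo_{\alpha_k}(c_k),
\end{equation}
and hence \eqref{e:scale}. Moreover $\log(\Phi\fp/y_k)\pge l_{k+1}$ for
$\fp\in\supp\varphi_k$, and $\log(\Phi\fp/l_{k+1})\pge\mu_{k+1}$ for
$\fp\in\supp\psi_k$.
\end{lemma}

\begin{proof}
The first two conditions in \eqref{e:adm} only depend on cuts over $\Phi H$.
The third is trivial if $y_k\succ1$. Otherwise it is equivalent by H3 to
$y_k\notin\fo_{\alpha_k}(E_{\alpha_k}\Phi\varphi_k)$, which again only depends
on the cut.

The monomials $\fm_k$ and $L_\gamma\fc_k$ with $\gamma<\alpha_k$ lie outside
$K$. So no element of $\Phi H$ is $\asymp l_{k+1}$ or $\asymp\mu_{k+1}$. The
two logarithms lie in $\Phi H\pm l_{k+1}$ and $\Phi H\pm\mu_{k+1}$,
respectively.
\end{proof}

Among the chains with code $\Sigma$, consider one that appears earliest in the
filtration. By Proposition~\ref{p:key}, it provides a hull
$H_\Sigma\subseteq K_\zeta$ such that no chain with code $\Sigma$ lies in
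$K_\zeta$. Unless stated otherwise, realizations are taken over $H_\Sigma$.

\begin{lemma}\label{l:conv}
A solution $c$ of $\Sigma^\Phi$ that satisfies \eqref{e:adm} for large $k$ is a
$\Phi$-realization. In particular, all chains with code $\Sigma$ are
$\mathrm{id}$-realizations.
\end{lemma}

\begin{proof}
Suppose not, and let $c^*$ be a realization. For some large $k$, there is an
$a_k\in H_\Sigma$ with $\Phi a_k$ weakly between $c_k$ and $c^*_k$. It starts a
solution $(a_j)$ of $\Sigma$ in $H_\Sigma$, with each $\Phi a_j$ between $c_j$
and $c_j^*$. The conditions \eqref{e:adm} are convex, by the previous proof. So
$(a_j)$ follows $\Sigma$. Its chain lies in $K_\zeta$, a contradiction.
\end{proof}

A code or chain is \emph{cyclic} if its equations eventually read
$L_\alpha\fc_k=\varphi-1/\fc_{k+1}$ with $\alpha,\varphi$ fixed. For a cyclic
chain, $\alpha$ is a limit strength. Indeed, if $\alpha=\lambda\omega$, then
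$\fc_{k+1}<L_\lambda\fc_k$ would give $L_\alpha\fc_{k+1}<L_\alpha\fc_k-1$.

\begin{lemma}\label{l:sep}
If $\fc$ is not cyclic, then for each large $k$, some element of $H_\Sigma$
lies between $\fc_k$ and a later term. Moreover, $\Sigma$ is not eventually
periodic.
\end{lemma}

\begin{proof}
Suppose that all $\fc_j$ with $j\ge k$ lie in one cut $C$ over $H_\Sigma$. A
non-zero $|\psi_j|$ would lie between $\fc_{j+2}$ and $\fc_j$, so $\psi_j=0$.
By \eqref{e:scale}, we have $L_\gamma C=C$ for $\gamma<\alpha_j$. We have
$L_{\alpha_j}C=C$ if and only if $\varphi_j=0$, since
$L_{\alpha_j}\fc_j$ is $\fc_{j+1}$ or is $\asymp\varphi_j$. Hence the indices
with $\varphi_j\ne0$ share one strength $\alpha$, and the others have
$\alpha_j<\alpha$. By C2 and C3, there are no others.

We have $\iota_j=-1$, as otherwise $\fc_{j+1}<\varphi_j<\fc_j$. So all numbers
$\varphi_j+\eps_j/\fc_{j+1}$ lie in the cut $L_\alpha C$. All monomials of all
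$\varphi_j$ lie above $1/C$. So if $\varphi_i\ne\varphi_j$, then their mean
would separate two of these numbers. Thus $\varphi_j$ is constant, and so is
$\eps_j$. As $(\fc_j)$ decreases, we have $\eps_j=-1$, and $\fc$ is cyclic.

If $\Sigma$ has a period $p$, then $\fc_k,\fc_{k+p},\fc_{k+2p},\ldots$ lie in
one cut for large $k$, by Lemma~\ref{l:conv}.
\end{proof}

\subsection{Families of chains}

If $\Sigma$ is the code of a non-cyclic chain, let $\X(\Sigma)$ be the class of
all chains with code $\Sigma$. For a limit strength $\alpha$ and $a\in\PP$, let
$\X_\alpha(a)$ be the class of cyclic chains of strength $\alpha$ with
$a-\varphi\prec1/\fc_k$ for large $k$. We call these classes \emph{families}.

To describe $\X_\alpha(a)$, put $F(x):=E_\alpha(a-1/x)$ and
\[ D_\alpha(a):=\{x:F^n(r)<x<L_\gamma E_\alpha a\text{ for all }n\ge0,\
r\in\R^>,\ \gamma<\alpha\}. \]
By H3 and \eqref{e:lim}, a positive $x\pge1$ lies below $\E_\alpha[E_\alpha a]$
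if and only if $F(x)$ does, and then $1/x\notin\fo_\alpha(F(x))$. So
$D_\alpha(a)$ is non-empty and $F$ permutes it.

Let $x\in D_\alpha(a)$ and $x_k:=F^{-k}(x)$. Let $\varphi$ be the sum of those
terms of $a$ that are $\succ1/x_k$ for all $k$. Then $a-\varphi\prec1/x_k$ for
large $k$, and $(x_k)$ follows the cyclic code given by $\alpha,\varphi$. So
its chain lies in $\X_\alpha(a)$. Every $\fc\in\X_\alpha(a)$ arises in this
way. Indeed, for large $k$, the number $a-L_\alpha\fc_k\sim1/\fc_{k+1}$ is not
in $\fo_\alpha(\fc_k)$, and Lemma~\ref{l:pert} shows that all $F^{-n}(\fc_k)$
exist and are $\sim\fc_{k+n}$. So $\fc_k\in D_\alpha(a)$.

\begin{remark}\label{r:sym}
In \cite[Section~7.1]{BH1}, a variant of H4 is stated in which
$L_\alpha\fa''-1/L_\gamma\fa$ is replaced by $L_\alpha\fa''-1/L_\gamma\fa''$.
This variant fails at limit strengths. The class $D:=D_\alpha(\omega)$ is a
union of classes $\E_\alpha[x]$, so its simplest element $\fa$ lies in
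$\Mo_\alpha$. None of the modified options lies in $L_\alpha D=\omega-1/D$. So
$L_\alpha\fa$ would be the simplest element $\omega-1/\fa$ of this class,
contrary to H3. The main theorem of \cite{BH1} does not depend on the variant,
and nothing in the present paper does.
\end{remark}

A linearly ordered class is \emph{saturated} if it has an element between any
two subsets $L<R$, possibly empty. By back and forth, each saturated class is
isomorphic to $\No$.

\begin{proposition}\label{p:label}
One can attach to each chain $\fc$ a germ $z(\fc)=(z_k(\fc))$ of a sequence of
numbers, compatibly with shifts, such that the following hold.
\begin{enumerate}
\item[(i)] The map $z$ sends $\X(\Sigma)$ bijectively onto the germs with
$z_k=\eps_k\iota_kz_{k+1}$. It sends $\X_\alpha(a)$ bijectively onto the germs
with $z_{k+1}=z_k-1$.
\item[(ii)] If $\fc,\fc'$ lie in a common family, then $z_k(\fc)-z_k(\fc')$ has
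the sign of $\fc_k-\fc'_k$ for large $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each family is the image of a class of solutions under the map that sends a
solution to its chain. We take the $\mathrm{id}$-realizations for $\X(\Sigma)$,
and the sequences $(x_k)$ above for $\X_\alpha(a)$. Ordered by their value at a
fixed index, these solutions form a saturated class. The fibre over $\fb$ is
convex. By Lemma~\ref{l:pert}, the solutions with $c_k\in\R^>\fb_k$ for some
large $k$ form a cofinal and coinitial subset of it. Hence the family inherits
a saturated order.

By Lemma~\ref{l:sep}, shifts act freely on the families $\X(\Sigma)$. In each
orbit, choose one family and an isomorphism of it with $\No$. This defines
$z_k$ at the fixed index. The relation in (i) and the shifts determine the rest.

Now fix a limit strength $\alpha$. The shift $s(\fc):=(\fc_{k+1})_k$ is an
automorphism of each $\X_\alpha(a)$, with $s(\fc)<\fc$. Any two saturated
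classes with such an automorphism are equivariantly isomorphic. Indeed, the
convex hulls of the orbits form saturated classes, which we match. Within
corresponding hulls we match two intervals $[s(x),x)$, each of which is a point
followed by a saturated class.

The intersection $\X_\alpha(a)\cap\X_\alpha(a')$ for $a\ne a'$ consists of
those $\fc\in\X_\alpha(a)$ with $\fc_k<x:=1/|a-a'|$ for large $k$. It is an
$s$-stable initial segment of both families. It is empty if $x<D_\alpha(a)$ and
is all of $\X_\alpha(a)$ if $x>D_\alpha(a)$. If $x\in D_\alpha(a)$, then the
chains of the $F^n(x)$ are cofinal in it. By symmetry, either the two families
coincide or their intersection has a cofinal subset.

Order $\PP$ in type $\On$. We define compatible isomorphisms
$Z:\X_\alpha(a)\to\No$ with $Z\circ s=Z-1$, by recursion on $a$. Suppose that
$\X_\alpha(a)$ differs from all earlier families. Then $Z$ is already defined
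on an initial segment with a cofinal subset, and maps it onto an initial
segment of $\No$. The two complements are saturated, so we can match them
equivariantly. With a global well-order, this matching is definable from $a$
and a set of earlier values, so the recursion is legitimate in NBG. We put
$z_k(\fc):=Z(\fc)-k$.
\end{proof}

We fix such \emph{labels} $z$ for the rest of the paper.

\section{The composition law}\label{s:comp}

\subsection{Regular morphisms}

Given a chain $\fb$ and an initial index $k_0$, define the monomials
\[ \Lambda_{k,\rho}:=\prod_{\rho<\sigma<\alpha_k}L_\sigma\fb_k,\qquad
\fj_k:=\Lambda_{k,0}\,\fm_k\succ1,\qquad J_k:=\prod_{k_0\le i<k}\fj_i. \]
Up to sign, $\fj_k$ is the derivative of $\log\fb_k$ with respect to
$\log\fb_{k+1}$. We have $\log\fj_k\sim L_2\fb_k$ and
$\supp\log\fj_k\pge\log\fb_{k+1}\succ\log\fj_{k+1}$. So the $\log\fj_k$ are
summable, the product $J_\infty$ exists, and
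\begin{equation}\label{e:J}
\log\frac{J_\infty}{J_k\,l_k}\sim\log\mu_k .
\end{equation}
A sequence $(c_k)$ is \emph{tight at} $\fb$ if $\eta_k:=\log(c_k/\fb_k)\prec1$
for large $k$ and the family $(J_k\eta_k)$ is summable. This does not depend on
$k_0$.

By Lemma~\ref{l:T}, a sequence $c_k\sim\fb_k$ solves a perturbation of the code
of $\fb$ if and only if
\begin{equation}\label{e:eta}
\eta_k+\sum_{n\ge2}h_{k,n}\eta_k^n=\Lambda_{k,0}\delta_k+
\eps_k\fj_k\bigl(\e^{\theta_k+\iota_k\eta_{k+1}}-1\bigr).
\end{equation}

\begin{lemma}\label{l:uniq}
A perturbation of the code of $\fb$ has at most one solution that is tight at
$\fb$.
\end{lemma}

\begin{proof}
For two such solutions, \eqref{e:eta} gives
$J_k(\eta_k-\eta'_k)\asymp J_{k+1}(\eta_{k+1}-\eta'_{k+1})$. These numbers form
a summable family, so they vanish.
\end{proof}

\begin{definition}
A morphism $\Phi$ is \emph{regular} if for each chain $\fc$ in its domain,
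there is a chain $\fb$ with $z(\fb)=z(\fc)$, such that $(\Phi\fc_k)$ is tight
at $\fb$ and $\Phi\fj_k(\fc)\sim\fj_k(\fb)$ for large $k$.
\end{definition}

\begin{lemma}\label{l:comp}
If $\Phi,\Psi:\No\to\No$ are regular, then so is $\Psi\Phi$.
\end{lemma}

\begin{proof}
Let $\Phi$ take $\fc$ to $\fb$ with errors $\eta_k$, and let $\Psi$ take $\fb$
to $\fa$ with errors $\eta'_k$. The errors of $\Psi\Phi$ are
$\Psi\eta_k+\eta'_k$. So we only need to show that $(J_k(\fa)\Psi\eta_k)$ is
summable. The family $(\Psi(J_k(\fb))\Psi\eta_k)$ is summable. For large $k_0$,
the quotient $J_k(\fa)/\Psi J_k(\fb)$ equals $\e^{-w_k}$, where $w_k$ is the
infinitesimal part of $\sum_{k_0\le i<k}\Psi\log\fj_i(\fb)$. Since
$(\Psi\log\fj_i(\fb))$ is summable, these quotients are supported in one
well-based set.
\end{proof}

The rest of this section proves the following theorem.

\begin{theorem}\label{t:reg}
For each $g\in\PP$, there is a unique regular morphism $\Phi_g:\No\to\No$ with
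$\Phi_g\omega=g$.
\end{theorem}

\subsection{Supports and summability}

Fix $g$. Let $\fW$ be the monoid generated by the infinitesimal monomials of
all $L_\gamma g$. It is well-based, by the strong linearity in H1. For
$v\succ1$, let $[v]$ be the monoid of all monomials $\fs$ with
$1\ple\fs\ple v^n$ for some $n$. A positive $y\not\asymp1$ is \emph{tame} if
\[ \supp y\subseteq\fd(y)\,\fW\,[\log y]. \]
A tame $y\in\PP$ has its support in $\fW[y]$. Expanding the exponential, we see
that each $L_\gamma g=\exp L_{\gamma+1}g$ is tame, and that for $v\succ1$,
\begin{equation}\label{e:tame}
\supp v\subseteq\fW[v]\ \Longrightarrow\ \e^v\text{ is tame}.
\end{equation}

\begin{lemma}\label{l:tame}
Let $\alpha>1$ and $c\in\PP$. Suppose that each monomial of $L_\alpha c$ has
the form $\fw\fs$, with $\fw\in\fW$ and $\fs^+\prec L_\gamma c$ for all
$\gamma<\alpha$. Then $L_\gamma c$ is tame for all $\gamma<\alpha$.
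\end{lemma}

\begin{proof}
We use induction on $\alpha$. Apply Lemma~\ref{l:T} to $\fb:=\fd_\alpha(c)$.
For large $\gamma$ we have $L_\gamma c=(L_\gamma\fb)\e^\eta$ with $\eta\prec1$.
Each monomial of $\eta$ is a product of factors $\Lambda_\rho\fw\fs$, where
$\rho\ge\gamma$ and $\fw\fs\in\supp L_\alpha c$. Since
$\Lambda_\rho\fs\in[L_{\gamma+1}c]$, the number $L_\gamma c$ is tame.

Say this holds for all $\gamma\ge\lambda n$, where $\lambda<\alpha$. If
$L_{\lambda(m+1)}c=L_\lambda L_{\lambda m}c$ is tame, then so are all
$L_{\lambda m+\rho}c$ with $\rho<\lambda$. This follows from \eqref{e:tame} if
$\lambda=1$, and from the induction hypothesis otherwise. We apply this for
$m=n-1,\ldots,0$.
\end{proof}

\begin{lemma}\label{l:sum}
Let $S\subseteq K(S)$, and let $\Phi:S\to\PP$ preserve $\prec$ and take tame
values. Suppose that for each $\fn\in S$, with $\log\fn=\sum r_\fp\fp$, the sum
$\sum r_\fp\Phi\fp$ exists and equals $\log\Phi\fn$. Then $\Phi$ extends
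uniquely to a strongly linear ordered field embedding of $K(S)$ that commutes
with $\log$. The images of all monomials other than $1$ are tame.
\end{lemma}

\begin{proof}
Let $\mathfrak M$ be the group of those monomials $\fm=\exp\sum r_\fp\fp$ of
$K(S)$ for which $\sum r_\fp\Phi\fp$ exists. Putting
$\Phi\fm:=\exp\sum r_\fp\Phi\fp$, we get a multiplicative map that preserves
$\prec$. We claim that it sends well-based subsets of $\mathfrak M$ to summable
families. As $S\subseteq\mathfrak M$, the claim first shows that $\mathfrak M$
contains all monomials of $K(S)$, and then yields the extension. Tameness
follows from \eqref{e:tame}.

If the claim fails, then there are $\fm_0\succ\fm_1\succ\cdots$ in
$\mathfrak M$ and $\fq_i\in\supp\Phi\fm_i$ with $\fq_0\ple\fq_1\ple\cdots$. We
can write $\fq_i/\fd(\Phi\fm_i)$ as the product of a finite word $A_i$. Each
letter $\fr$ of $A_i$ is an infinitesimal monomial of some $\Phi\fp$ with
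$\fp\in\supp\log\fm_i$. Put $T_{ij}:=\Phi(\fm_i/\fm_j)$. For letters $\fr$ of
$A_i$ and $\fr'$ of $A_j$, define
\[ (i,\fr)\lhd(j,\fr')\iff i<j\text{ and }(\fr'/\fr)^n\prec T_{ij}\text{ for
all }n. \]
This is a strict partial order, because $T_{ij}T_{jk}=T_{ik}$.

It is a well partial order. As the words are finite, it suffices to consider a
sequence $(i_k,\fr_k)$ with $i_k$ strictly increasing. Let
$\fr_k\in\supp\Phi\fp_k$ as above, and write $\fr_k=\fw_k\fs_k$ with
$\fw_k\in\fW$ and $\fs_k\in[\Phi\fp_k]$. Passing to a subsequence, we may
assume that $(\fw_k)$ is weakly decreasing. If all $\fp_k$ lie in
$\supp\log\fm_{i_0}$, then all $\fr_k$ lie in one well-based set, so
$\fr_k\pge\fr_l$ for some $k<l$. Otherwise some $\fp_l$ lies in
$\supp\log(\fm_{i_0}/\fm_{i_l})$. Then $\Phi\fp_l\ple\log T_{i_0i_l}$ and
$\fr_l/\fr_0\ple\fs_l$, so $(i_0,\fr_0)\lhd(i_l,\fr_l)$.

By Higman's lemma \cite{Hig}, some $A_i$ embeds along $\lhd$ into a later
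$A_j$. The unused letters are infinitesimal, so $\fq_j/\fq_i$ is at most of the
order of $T_{ij}^{-1}\prod(\fr'/\fr)\prec1$. This is a contradiction.
\end{proof}

\subsection{Inductive setting}

We define $\Phi$ on $S_\xi$ by recursion, maintaining the following hypothesis.
\begin{description}
\item[$\mathbf I_\xi$] The map $\Phi$ extends to a regular morphism on $K_\xi$
with $\Phi\omega=g$, and $\Phi\fm$ is tame for every monomial $\fm\ne1$ of
$K_\xi$.
\end{description}
For $\xi=0$ we take $\Phi(f\circ\omega):=f\circ g$. At limits we apply
Lemmas~\ref{l:sum} and~\ref{l:closed}. By Proposition~\ref{p:key}, regularity
only needs to be checked for the chain adjoined in each step N.

In a step E of strength $1$, the new element already lies in $K_\xi$, and the
same two lemmas apply. Consider a step E that adjoins $\fc$ with strength
$\alpha>1$. Put $c:=E_\alpha\Phi L_\alpha\fc$ and
$\Phi L_{\gamma+1}\fc:=L_{\gamma+1}c$ for $\gamma<\alpha$. The function
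$L_\alpha E_\gamma:a\mapsto\ell_\alpha^{\uparrow\gamma}\circ a$ is increasing,
preserves $K_\xi\cap\PP$ and commutes with $\Phi$. Hence, over $K_\xi$,
\begin{equation}\label{e:match}
L_\alpha c\text{ matches }L_\alpha\fc\ \Longrightarrow\ L_\gamma c\text{
matches }L_\gamma\fc\text{ for all }\gamma<\alpha.
\end{equation}
So $\Phi$ is well defined on $S_{\xi+1}$ and preserves $\prec$. For
$\fp\in\supp L_\alpha\fc$, it also follows from H3 that
$(\Phi\fp)^+\prec L_\gamma c$ for all $\gamma<\alpha$. Thus the new values are
tame, by Lemma~\ref{l:tame}. Lemmas~\ref{l:sum} and~\ref{l:closed} now give
$\mathbf I_{\xi+1}$.

\subsection{Adjoining a chain}

Suppose that step $\xi$ adjoins a chain $\fc$ with code $\Sigma$.

\begin{lemma}\label{l:A}
Let $c$ be a $\Phi$-realization, and let
$\fF:=\{\fm\in\Mo:\fm^+\prec c_k\text{ for all large }k\}$. Then $c$ follows a
code $\Sigma^\natural=(\alpha_k,\varphi_k^\natural,\eps_k,\psi_k^\natural,
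\iota_k)$, which depends on $c$ only through $\fF$ and is cyclic only if
$\Sigma$ is. Let $\fb$ be the chain of $c$, and put
$\delta_k:=\Phi\varphi_k-\varphi_k^\natural$ and
$\theta_k:=\Phi\psi_k-\psi_k^\natural$. For a suitable $k_0$ and $k\ge k_0$, the
following hold.
\begin{enumerate}
\item[(i)] All $\delta_k,\theta_k$ are dominated by one monomial below $\fF$.
\item[(ii)] For $\fp\in\supp\varphi_k$, the coset $\fd(\Phi\fp)\fF$ meets
$\supp\varphi_k^\natural$. The same holds for $\psi_k$.
\item[(iii)] The numbers $s_k:=J_k\Lambda_{k,0}\delta_k$ and
$t_k:=J_{k+1}\theta_k$, formed with $\fb$, are infinitesimal, and the families
$(s_k)$ and $(t_k)$ are summable.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:scale}, the class $\fF$ is a convex subgroup of $\Mo$. Let $\fw^*$
be the largest element of $\fW\setminus\fF$, or any monomial below $\fF$ if
$\fW\subseteq\fF$. Choose a large $k_0$ with $c_{k_0}\ple\log\fw^*$, and let
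$k\ge k_0$.

Let $\fp\ne1$ be a monomial of $\varphi_k$ or $\psi_k$. Lemma~\ref{l:margin}
gives $(\Phi\fp)^+\ple l_k$. Each monomial of $\Phi\fp$ has the form
$\fd(\Phi\fp)\fw\fs$, with $\fw\in\fW$, $\fs\in[\log\Phi\fp]$ and
$\fw\ple\fw\fs\ple1$. If $\fw\in\fF$, then this monomial lies in
$\fd(\Phi\fp)\fF$, and so is $\succ1/c_k$. Otherwise $\fw\ple\fw^*$, and the
monomial is $\prec\sqrt{\fw^*}\prec1/c_{k_0}$.

Let $\varphi_k^\natural,\psi_k^\natural$ be the parts of
$\Phi\varphi_k,\Phi\psi_k$ above $\sqrt{\fw^*}$. This gives (i). Among the
$\fd(\Phi\fp)$ in a given coset of $\fF$, the largest occurs in no other
$\Phi\fp$, so it does not cancel. This gives (ii). The dominant terms of
$\Phi\varphi_k$, $\Phi\psi_k$ and $\Phi(\varphi_k-\varphi_{k+1})$ survive the
truncation. So $\Sigma^\natural$ is a code, and it is cyclic only if $\Sigma$
is. The quotients in Lemma~\ref{l:margin} lie above $\fF$, so $c$ follows
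$\Sigma^\natural$.

Each monomial of $s_k$ or $t_k$ has the form $J_\infty\fw\fq$, where
$\fw\in\fW$, $\fw\ple\fw^*$, and, respectively,
\[ \fq\asymp\fs\,\frac{\Phi\fp}{y_k}\,\frac{J_{k+1}}{J_\infty}\qquad\text{or}
\qquad\fq\asymp\fs\,\frac{\Phi\fp}{l_{k+1}}\,\frac{J_{k+1}l_{k+1}}{J_\infty}. \]
In both cases $\fs\pge1$. By Lemma~\ref{l:margin} and \eqref{e:J}, the
logarithm of the middle factor is positive, is $\pge l_{k+2}$, and dominates
that of the last factor. Hence $c_{k+3}\prec\fq\prec c_k$. As $\fW$ is
well-based, any sequence of such monomials with $k\to\infty$ has a strictly
decreasing subsequence. This proves summability. Finally,
$J_\infty\fw\fq\prec c_{k_0}^2\fw^*\prec1$.
\end{proof}

We now define two families $\X\ni\fc$ and $\X'$. If $\fc$ is cyclic, we take
$\X:=\X_\alpha(\varphi)$ and $\X':=\X_\alpha(\Phi\varphi)$. The bounds that
define $D_\alpha(\varphi)$ lie in $H_\Sigma$, and $\Phi$ maps them to those
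that define $D_\alpha(\Phi\varphi)$. If $\fc$ is not cyclic, then all
realizations have the same $\fF$, by Lemma~\ref{l:sep}. We then take
$\X:=\X(\Sigma)$ and $\X':=\X(\Sigma^\natural)$.

In both cases, the chain of every $\Phi$-realization lies in $\X'$. From now
on, $\fb$ denotes the unique chain in $\X'$ with $z(\fb)=z(\fc)$.

\begin{lemma}\label{l:B}
The sequence $\Sigma^\Phi$ is a perturbation of the code of $\fb$. If $c$ is a
solution with $c_k\sim\fb_k$, then $c_k$ matches $\fc_k$ over all of $K_\xi$
for large $k$.
\end{lemma}

\begin{proof}
In the cyclic case, the first claim holds by definition, and
$c_k\in D_\alpha(\Phi\varphi)$. In the other case, all chains with code
$\Sigma^\natural$ have the same $\fF$, by Lemmas~\ref{l:conv} and~\ref{l:sep}.
So the first claim follows from Lemma~\ref{l:A}(i). Apply
Lemma~\ref{l:margin} to $\fb$ and the identity map. Together with
Lemma~\ref{l:A}(ii), this shows that $c$ satisfies \eqref{e:adm}. So $c$ is a
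$\Phi$-realization, by Lemma~\ref{l:conv}.

Let $a\in K_\xi$. Suppose that $a$ lies outside $D_\alpha(\varphi)$ in the
cyclic case, or outside the cut of $\fc_k$ over $H_\Sigma$ in the other case.
Then $\Phi a-c_k$ has the sign of $a-\fc_k$, by the previous paragraph.

Otherwise $a_k:=a$ starts a solution $(a_j)$ of $\Sigma$ in $K_\xi$. Its chain
$\fc'\in\X$ lies in $K_\xi$, so $\fc'\ne\fc$. The chain $\fb'$ of $(\Phi a_j)$
lies in $\X'$, and $z(\fb')=z(\fc')$ by $\mathbf I_\xi$. By
Proposition~\ref{p:label}(ii), the numbers
\[ a_j-\fc_j,\qquad\fc'_j-\fc_j,\qquad\fb'_j-\fb_j,\qquad\Phi a_j-c_j \]
have the same sign for large $j$. By monotonicity, $a-\fc_k$ and $\Phi a-c_k$
have the same sign too.
\end{proof}

Such solutions exist by Lemma~\ref{l:pert}. They are realizations, so
Lemma~\ref{l:A} applies to $\fb$. We also record a consequence of
\eqref{e:tame} and Lemma~\ref{l:tame}. If $c_k,c_{k+1}$ satisfy \eqref{e:adm}
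and the $k$-th equation of $\Sigma^\Phi$, then
\begin{equation}\label{e:desc}
\log c_{k+1}\text{ tame}\ \Longrightarrow\ y_k\text{ tame}\ \Longrightarrow\
L_{\gamma+1}c_k\text{ tame for all }\gamma<\alpha_k.
\end{equation}

\begin{lemma}\label{l:C}
There is a solution $c$ of $\Sigma^\Phi$ that is tight at $\fb$, with
$\log c_k$ tame for all large $k$.
\end{lemma}

\begin{proof}
In terms of $x_k:=J_k\eta_k$ for $k\ge k_0$, equation \eqref{e:eta} reads
\begin{equation}\label{e:x}
x_k+\sum_{n\ge2}\frac{h_{k,n}}{J_k^{n-1}}\,x_k^n=
s_k+\eps_k\sum_{n\ge1}\frac{(t_k+\iota_kx_{k+1})^n}{n!\,J_{k+1}^{n-1}}.
\end{equation}
The monomials $\Lambda_{k,\rho}/(\Lambda_{k,0}J_k)\ple1$ with $\rho<\alpha_k$
decrease lexicographically in $(k,\rho)$, because
$\Lambda_{k,\rho}\fm_k\succ1$. Together with the monomials of all $s_k,t_k$,
they generate a well-based monoid $\mathfrak N$. The coefficients of
\eqref{e:x} lie in the ring $\R[[\mathfrak N]]$.

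Let $I_k$ be the ideal of series supported in
$\mathfrak N\cdot\bigcup_{j\ge k}(\supp s_j\cup\supp t_j)$. By
Lemma~\ref{l:A}(iii), its elements are infinitesimal, and each monomial lies in
only finitely many $I_k$. So every sequence whose $k$-th term lies in $I_k$ is
summable.

By formal reversion, \eqref{e:x} expresses $x_k$ as a power series in
$s_k,t_k,x_{k+1}$ over $\R[[\mathfrak N]]$, without constant term. For
$N\ge k_0$, put $x^N_N:=0$ and solve for $x^N_{N-1},\ldots,x^N_{k_0}$. Then
$x^N_k\in I_k$ and $x_k^{N+1}-x_k^N\in I_N$. So
\[ x_k:=\sum_{N\ge k}(x_k^{N+1}-x_k^N)\in I_k \]
is defined. It satisfies \eqref{e:x} modulo every $I_N$, hence exactly. This
yields a tight solution.

The approximations $c_k^N\sim\fb_k$ satisfy \eqref{e:adm}, and $\log c^N_N$ is
a monomial. By \eqref{e:desc}, all $\log c_k^N$ are tame. Each monomial of
$\log c_k$ occurs in some $\log c_k^N$, so $\log c_k$ is tame.
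\end{proof}

\subsection{End of the inductive proof}

Take the solution of Lemma~\ref{l:C}. If $c_{k+1}$ matches $\fc_{k+1}$ over
$K_\xi$, then $\Phi\varphi_k+\eps_ky_k$ matches $L_{\alpha_k}\fc_k$. So by
Lemma~\ref{l:B} and \eqref{e:match}, the solution extends to all $k\ge0$, and
$L_\gamma c_k$ matches $L_\gamma\fc_k$ over $K_\xi$ for $\gamma\le\alpha_k$.
Lemma~\ref{l:margin} applies at every index, using the hull provided by the
step N.

Put $\Phi L_{\gamma+1}\fc_k:=L_{\gamma+1}c_k$ for $\gamma<\alpha_k$. These
values are tame, by \eqref{e:desc}. Both the new monomials and their images
decrease for $\prec$ lexicographically in $(k,\gamma)$, by \eqref{e:scale}.
Hence $\Phi$ preserves $\prec$ on $S_{\xi+1}$. The condition on logarithms in
Lemma~\ref{l:sum} is clear if $\alpha_k>1$. If $\alpha_k=1$, it is the equation
$\log y_k=\Phi\psi_k+\iota_k\log c_{k+1}$.

Lemmas~\ref{l:sum} and~\ref{l:closed} yield a morphism on $K_{\xi+1}$ with
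$\Phi\fc_k=c_k$. For large $k$, we have $c_k\sim\fb_k$ and $y_k\sim\fm_k(\fb)$,
so $\Phi\fj_k(\fc)\sim\fj_k(\fb)$. This proves $\mathbf I_{\xi+1}$, and with it
the existence part of Theorem~\ref{t:reg}.

Let $\Psi$ be another regular morphism with $\Psi\omega=g$. Apply
Lemma~\ref{l:ind} to the class of monomials on which $\Phi$ and $\Psi$ agree.
Only (iii) needs an argument. There $(\Psi\fc_k)$ is a $\Phi$-realization. Its
chain lies in $\X'$ and has label $z(\fc)$, so it is $\fb$. We conclude by
Lemma~\ref{l:uniq}. This proves Theorem~\ref{t:reg}.

We now define
\[ f\circ g:=\Phi_gf\qquad(f\in\No,\ g\in\PP). \]
Uniqueness and Lemma~\ref{l:comp} give $\Phi_\omega=\mathrm{id}$ and
$\Phi_h\Phi_g=\Phi_{g\circ h}$. So $\circ$ is associative with identity
$\omega$. We will need to know when a chain is sent to itself.

\begin{lemma}\label{l:fix}
Let the chain $\fc$ adjoined at step $\xi$ have almost all its terms in a
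convex subgroup $\fS$. Suppose that $\Phi:=\Phi_g$ satisfies $\Phi\fp\sim\fp$
for all $\fp\in\fS\cap K_\xi$, and that $\Sigma^\Phi$ is a perturbation of the
code of $\fc$. Then $(\Phi\fc_k)$ is tight at $\fc$.
\end{lemma}

\begin{proof}
It suffices to show that $\fc\in\X'$. In the cyclic case this holds by
definition. Otherwise, by Lemma~\ref{l:sep}, almost all $\fc_k$ lie between two
elements of $H_\Sigma\cap\PP$ with dominant monomials in $\fS$. All
$a\in H_\Sigma$ between these satisfy $\Phi a\sim a\not\asymp\fc_k$. So a
solution of $\Sigma^\Phi$ with $c_k\sim\fc_k$ is a $\Phi$-realization.
\end{proof}

\section{The derivation}\label{s:der}

From now on we identify $\ell_\gamma$ with $L_\gamma\omega$.

\subsection{Defining the derivation}

\begin{proposition}\label{p:der}
There is a unique strongly linear derivation $\partial$ on $\No$ such that
$\partial\omega=1$, such that $\partial(f\circ a)=(f'\circ a)\,\partial a$ for
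all $f\in\LL$ and $a\in\PP$, and such that $(J_k\fc_k^\dagger)$ is summable for
every chain $\fc$. It preserves $\R[[\fS]]$ for each convex subgroup
$\fS\ni\omega$.
\end{proposition}

\begin{proof}
Let $\fS\ni\omega$ be a proper convex subgroup, and let $\ft\prec\fS$ be a
monomial. Put $R:=\R[[\fS]][[\ft]]\subseteq\No$ and $\Phi:=\Phi_{\omega+\ft}$.
We claim that $\Phi\fm\in\fm+\ft R$ for all $\fm\in\fS$. By H1 this holds for
the $\ell_\gamma$, so $\fW\subseteq\{1\}\cup\ft R$. Condition (i) of
Lemma~\ref{l:ind} is clear, and (ii) follows from Lemma~\ref{l:T}. In (iii),
Lemma~\ref{l:fix} gives $\Phi\fm_k\sim\fm_k$, and tameness then gives
$\Phi\fm_k\in\fm_k+\ft R$.

So we may define $\partial:\R[[\fS]]\to\R[[\fS]]$ by
\begin{equation}\label{e:der}
a\circ(\omega+\ft)\in a+\ft\,\partial a+\ft^2R.
\end{equation}
This is a strongly linear derivation. The chain rule for $\LL$ follows from H1.
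Summability of $(J_k\fc_k^\dagger)$ follows from tightness, by taking
coefficients of $\ft$.

Any derivation $\R[[\fS]]\to\No$ with the listed properties satisfies
\begin{equation}\label{e:dag}
J_k\fc_k^\dagger=J_k\Lambda_{k,0}\,\partial\varphi_k+\eps_kJ_{k+1}\,
\partial\psi_k+\eps_k\iota_kJ_{k+1}\fc_{k+1}^\dagger
\end{equation}
along chains. By summability, the numbers $\partial\varphi_j,\partial\psi_j$
with $j\ge k$ therefore determine $\fc_k^\dagger$. By Lemma~\ref{l:ind}, there
is only one such derivation. So the derivations for the various $\fS$ and $\ft$
glue together. Every set of numbers lies in one of the fields $\R[[\fS]]$.
\end{proof}

\begin{lemma}\label{l:bound}
We have $\fm^\dagger\ple\ell_\gamma^\dagger(\log\fm)^2$ for all $\fm\in\Mo$ and
$\gamma\in\On$.
\end{lemma}

\begin{proof}
Fix $\gamma$ and apply Lemma~\ref{l:ind}. The bound holds for each
$\ell_\beta$, since $\ell_\beta^\dagger=\prod_{\rho\le\beta}\ell_\rho^{-1}$. If
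it holds on $\supp v$, where $v\succ1$, then
$\partial v\ple\ell_\gamma^\dagger v^2$. This gives (i). It also gives (ii),
because $(L_\beta\fc)^\dagger=\Lambda_\beta\,\partial L_\alpha\fc$ and
$\Lambda_\beta(L_\alpha\fc)^2\prec(L_{\beta+1}\fc)^2$.

For (iii), equation \eqref{e:dag} expresses $\fc_k^\dagger$ as a sum of terms
$\pm(J_j/J_k)\Lambda_{j,0}\,\partial\varphi_j$ and
$\pm(J_{j+1}/J_k)\,\partial\psi_j$ with $j\ge k$. By \eqref{e:scale}, each term
is $\ple\ell_\gamma^\dagger\,(\log\fc_k)(L_2\fc_k)^n$ for some $n$. So the
bound holds for $\fc_k$, and then for $\fm_k$, when $k$ is large.
\end{proof}

In particular, $\partial\delta\prec\ell_\gamma^\dagger\prec\ell_\gamma'$ for
all $\delta\prec1$ and all $\gamma$. Given $a\in\PP$, we have
$L_\gamma a-\ell_\gamma\prec1$ for some $\gamma$, by H2. So
$(\ell_\gamma'\circ a)\,\partial a\sim\ell_\gamma'$, whence $\partial a>0$.
Each non-real number has the form $\pm a$ or $r\pm1/a$ with $a\in\PP$ and
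$r\in\R$, so the kernel of $\partial$ is $\R$. Thus $\No$ is an H-field with
small derivation. As in any H-field \cite{ADH17}, we have
$a\ple b\iff\partial a\ple\partial b$ for non-zero $a,b\not\asymp1$.

\subsection{Integration}

The next lemma abstracts the way integrals are found in \cite{BM18}.

\begin{lemma}\label{l:approx}
Let $\Delta:\No\to\No$ be strongly linear, let $M\subseteq\Mo$ be a class on
which $\Delta$ preserves $\prec$, and let $b\in\No$. Suppose that whenever
$0\ne b-\Delta f\ple b$, there is an $\fm\in M$ with
$\Delta\fm\asymp b-\Delta f$. Then $b\in\Delta(\No)$.
\end{lemma}

\begin{proof}
Suppose not. Recursively define
$f_\xi:=\sum_{\zeta<\xi}r_\zeta\fm_\zeta$ for all ordinals $\xi$, choosing
$r_\xi\in\R$ and $\fm_\xi\in M$ with $r_\xi\Delta\fm_\xi\sim b-\Delta f_\xi$.
By induction, the monomials $\fn_\xi:=\fd(\Delta\fm_\xi)$ decrease strictly,
and hence so do the $\fm_\xi$. Each $\fn_\xi$ lies in the set
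$B_\xi:=\supp b\cup\bigcup_{\zeta<\xi}\supp\Delta\fm_\zeta$. Closing off in
$\omega$ steps, we find a $\xi$ such that $\fn_\zeta\in B_\xi$ implies
$\zeta<\xi$. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:int}
For each monomial $\fn$, there is a monomial $\fm\ne1$ with
$\partial\fm\asymp\fn$. It lies in the convex subgroup generated by $\fn$ and
$\omega$.
\end{lemma}

\begin{proof}
Choose $\rho<\gamma$ with $\ell_{\rho+1}\notin\supp\log\fn$. Put
$\fa:=\fn/\ell_\gamma^\dagger$ and $\fq:=\fd(\log\fa)$. Then
$\fq\succ\ell_{\gamma+1}$, so
$1\prec\partial\fq/\ell_\gamma^\dagger\ple\fq^2$ by Lemma~\ref{l:bound}. Hence
$\fm:=\fd(\fn/\partial\fq)$ satisfies $\log\fm\sim\log\fa\asymp\fq$. So
$\fm^\dagger\asymp\partial\fq$ and $\partial\fm\asymp\fn$.
\end{proof}

By these two lemmas, $\partial$ is surjective. For the elementary equivalence
in Theorem~\ref{t:more}, we follow the method of \cite{ADH19} and use two
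results from \cite[Corollary~11.7.15, Theorem~15.0.1 and Chapter~16]{ADH17}.
First, an H-field with surjective derivation that is a directed union of
spherically complete grounded H-subfields is $\omega$-free and newtonian.
Second, the theory of $\omega$-free newtonian Liouville closed H-fields with
small derivation is complete and model complete, and it holds in the
transseries.

Any set of numbers lies in $K(S)$ for some set $S$. Enlarging $S$ countably
often, we may assume that $\partial S\subseteq K(S)$. Choose $\gamma$ with
$\ell_{\gamma+1}\prec S$, and add all $\ell_{\beta+1}$ with $\beta\le\gamma$ to
$S$. Then $K(S)$ is a set-sized, real closed, spherically complete H-subfield.
It is grounded because $S$ has a least element. Now take an increasing sequence
of such fields, each containing exponentials and integrals of all elements of
the previous one. Its union is a model of the above theory. So $\No$ is a
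directed union of models, and it is itself a model by model completeness.

\section{The rules of calculus}\label{s:calc}

\subsection{Taylor expansions}

We use a lemma of van der Hoeven \cite{vdH01}, whose short proof we recall.

\begin{lemma}\label{l:noeth}
For each $\fm\in\fS$, let $\Gamma(\fm)\subseteq\fS$ be a set of monomials
$\prec\fm$. Suppose that for each well-based set $A\subseteq\fS$, the sets
$\Gamma(\fm)$ with $\fm\in A$ have a well-based union, and that no monomial
lies in infinitely many of them. Then the same holds for the iterates
$\Gamma^n(\fm)$ with $\fm\in A$ and $n\ge0$.
\end{lemma}

\begin{proof}
A path is a finite sequence $\fm_0,\ldots,\fm_n$ with $\fm_0\in A$ and
$\fm_{i+1}\in\Gamma(\fm_i)$. If the claim fails, then there is an infinite list
of distinct paths with weakly increasing ends. Choose one with successively
minimal lengths. Almost all its paths have $n>0$; remove their ends. The
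shortened paths admit no such list, since a sublist of it could be appended to
an initial part of the first list, contrary to minimality. So their ends form a
well-based set, and each end is attained finitely often. This contradicts the
hypothesis on $\Gamma$.
\end{proof}

For $0\ne\delta\prec\omega$, let
$\fS_\delta:=\{\fm\in\Mo:\fm^\dagger\delta\prec1\}$. This is a convex subgroup
containing $\omega$. It also contains $\fe:=\fd(\delta)$, since
$\partial\fe\prec1$. We have $\delta\,\partial a\prec a$ for all non-zero
$a\in\R[[\fS_\delta]]$.

\begin{proposition}\label{p:taylor}
For $f\in\R[[\fS_\delta]]$, we have
$f\circ(\omega+\delta)=\sum_n\delta^n\partial^nf/n!$.
\end{proposition}

\begin{proof}
Let $B\subseteq\fS_\delta$ be a well-based set of infinitesimals that contains
$\supp\partial\fe$. Lemma~\ref{l:noeth} applies to
$\Gamma(\fm):=\supp(\fe\,\partial\fm)\cup\fm B$. We have
$\fe^{n+1}\partial^{n+1}f=(\fe\partial-n\,\partial\fe)(\fe^n\partial^nf)$, so
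$\supp\fe^n\partial^n\fm\subseteq\Gamma^n(\fm)$. Hence the right hand side
defines a strongly linear map $T$ on $\R[[\fS_\delta]]$, with $Tf\sim f$ for
$f\ne0$. By the Leibniz rule, it is an ordered field embedding.

For positive infinite $a$, Fa\`a di Bruno's formula and H1 give
\[ TL_\alpha a=\sum_n\frac{a^n(\ell_\alpha^{(n)}\circ a)}{n!}
\Bigl(\frac{Ta-a}a\Bigr)^n=L_\alpha Ta. \]
The rearrangement is justified because all $\ell_0^n\ell_\alpha^{(n)}$ are
supported in one well-based set. So $T$ commutes with all $L_\gamma$, and it is
a morphism, as in the proof of Lemma~\ref{l:crit}.

Let $\fc$ be a chain in $\fS_\delta$. Then $J_\infty\in\fS_\delta$. So we may
enlarge $B$ to contain $\supp\fe\,\partial\fp$ for all
$\fp\in\supp\log J_\infty$. The numbers
$w_{k,n}:=J_k\fe^n\partial^n(\fc_k^\dagger)$ satisfy
$w_{k,n+1}=(\fe\partial-n\,\partial\fe-\fe J_k^\dagger)w_{k,n}$, and
$(w_{k,0})$ is summable. By Lemma~\ref{l:noeth}, the family $(w_{k,n})$ is
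summable. Since
\[ J_k\log\frac{T\fc_k}{\fc_k}=\delta\sum_{n\ge0}
\frac{(\delta/\fe)^n}{(n+1)!}\,w_{k,n}, \]
the sequence $(T\fc_k)$ is tight at $\fc$.

Now apply Lemma~\ref{l:ind} to the monomials on which $T$ agrees with
$\Phi:=\Phi_{\omega+\delta}$. Only (iii) needs an argument. There $(T\fc_k)$
solves $\Sigma^\Phi$. Since $T\fc_k\sim\fc_k$ and $T\fm_k\sim\fm_k$, we see
from H3 that $\Sigma^\Phi$ is a perturbation of the code of $\fc$.
Lemmas~\ref{l:fix} and~\ref{l:uniq} give $\Phi\fc_k=T\fc_k$ for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

\emph{Inverses.} Each $\ell_\gamma$ has the inverse $E_\gamma\omega$. By H2,
every $g\in\PP$ is conjugate by some $\ell_\gamma$ to a number $h$ with
$h-\omega\prec1$. Apply Lemma~\ref{l:approx} to $\Delta:=\Phi_h$, $M:=\Mo$ and
$b:=\omega$. Let $0\ne d:=\omega-f\circ h\ple\omega$. If $d\asymp\omega$, take
$\fm:=\omega$. Otherwise $f\in\PP$, and Proposition~\ref{p:taylor} gives
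\[ (\fd(d)\circ f)\circ h=\fd(d)\circ(\omega-d)\asymp d. \]
So we may take $\fm:=\fd(\fd(d)\circ f)$. Hence $h$ has a left inverse, and so
does $g$. Thus $\PP$ is a group and each $\Phi_g$ is bijective. This proves (a)
and (b).

\emph{Taylor's formula.} To get (e), apply Proposition~\ref{p:taylor} to
$\delta\circ g^{\mathrm{inv}}$ and compose on the right with $g$.

\emph{The chain rule.} Take $\fS$ and $\ft$ as in \eqref{e:der}, such that
$\R[[\fS]]$ contains $g$, all $(\partial^nf)\circ g$, and all
$\fm^\dagger\circ g$ with $\fm\in\supp f$. Then $g\circ(\omega+\ft)=g+\delta$
with $\delta\in\ft\,\partial g+\ft^2R$. Using (e), compare the coefficients of
$\ft$ in $(f\circ g)\circ(\omega+\ft)=f\circ(g+\delta)$. This completes (c).

\emph{Monotonicity.} We reduce to a perturbation of the identity, as in
\cite{Man}. It suffices to treat $f\in\PP$. Since the $L_\gamma$ are
increasing, we may assume that $f=\omega+\eta$ with $\eta\prec1$. Composing
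with $g^{\mathrm{inv}}$, we may assume that $g=\omega$ and $h=\omega+\delta$.
It now suffices to show that $\fm\circ h-\fm\prec\delta$ for each monomial
$\fm\prec1$.

This is clear if $\delta\pge1$, so let $\delta\prec1$. If $\fm\in\fS_\delta$,
then $\fm\circ h-\fm\sim\delta\,\partial\fm\prec\delta$. Otherwise
$\fm\prec\fd(\delta)$ by convexity, and
$\fm\circ h\prec\fd(\delta)\circ h\asymp\delta$. This proves (d). \qed

\subsection{Abel's equation}

We complete the proof of Theorem~\ref{t:more}. The analogous statement for
finitely nested hyperseries is due to Bagayoko \cite{Bag25}.

Let $g>\omega$. After a conjugation, we may assume that $g=\omega+\delta$ with
$0<\delta\prec1$. Put $\Delta f:=f\circ g-f$. By Theorem~\ref{t:main}(d), the
$\R$-linear map $\partial f\mapsto\Delta f$ preserves signs, so it preserves
$\prec$ and $\ple$. In particular, $\Delta$ preserves $\prec$ on
$M:=\Mo\setminus\{1\}$. We claim that each monomial $\fn$ is $\asymp\Delta\fm$
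for some $\fm\in M$.

If $\fn\in\fS_\delta$, then Lemma~\ref{l:int} gives an $\fm\in\fS_\delta$ with
$\partial\fm\asymp\fn/\delta$. Then
$\Delta\fm\sim\delta\,\partial\fm\asymp\fn$. The case $\fn=1$ shows that
$\partial f\pge1/\delta$ implies $\Delta f\pge1$.

If $\fn\notin\fS_\delta$, we therefore have $\Delta\log\fn\pge1$, so
$\fn\circ g\not\sim\fn$. If $\fn\circ g\ple\fn$, take $\fm:=\fn$. Otherwise
take $\fm:=\fd(\fn\circ g^{\mathrm{inv}})\prec\fn$. This proves the claim.

By Lemma~\ref{l:approx}, there is a $V$ with $\Delta V=1$. It is infinite with
$\partial V>0$, so $V\in\PP$. Thus every $g>\omega$ is conjugate to $\omega+1$.
Taking inverses, every $g<\omega$ is conjugate to $\omega-1$. Conjugation
preserves the order, so there are exactly three conjugacy classes. \qed

\end{document}
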